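\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{tikz,pgfplots}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ECH}{\mathrm{ECH}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}

\title{Polydisks never fill the four-ball}
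\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic embeddings in four dimensions, polydisks, full fillings, almost toric fibrations, embedded contact homology}
\subjclass{53D05, 53D42}

\begin{document}

\begin{abstract}
Let $p(a)$ be the infimal capacity of a four-ball into which the polydisk $P(a,1)$ embeds symplectically. We give an explicit piecewise linear function $s$ with $s(a)-1\le p(a)\le s(a)$ for all $a\geq 1$. For the upper bound, we use almost toric fibrations, as did Magill (arXiv:2204.12460), who constructed full fillings by ellipsoids from long sequences of almost toric mutations. Here a periodic sequence of mutations of $\CP^2$ displays the polydisk as a spiral. The resulting embeddings improve on multiple symplectic folding for every $a>4$. The lower bound comes from an induction along the $U$-map of filtered embedded contact homology. It shows that no polydisk, however thin, fully fills the ball, $\CP^2$, or a four-dimensional ellipsoid.
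\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $a\ge 1$, the {\bf polydisk embedding function} of the four-dimensional ball is
\[ p(a):=\inf\{c \ | \ P(a,1)\se B(c)\}. \]
The polydisk and the ellipsoid in $\C^2$ are
\[ P(a,b)=\{\pi|z_1|^2\le a,\ \pi|z_2|^2\le b\},\qquad
E(\alpha,\beta)=\Big\{\tfrac{\pi|z_1|^2}{\alpha}+\tfrac{\pi|z_2|^2}{\beta}<1\Big\}, \]
and $B(c):=E(c,c)$. We also use the closed target $\CP^2_c$, in which a line has area $c$. By Lemma~\ref{lem:line}, it has the same embedding function as the ball.

Comparing volumes gives
\[ p(a)\ge\sqrt{2a}. \]
We say that a domain {\bf fully fills} $(X,\omega)$ if the two have the same volume and the domain embeds in $(X,\lambda\omega)$ for every $\lambda>1$. All sufficiently thin ellipsoids fully fill a ball \cite{McS}, and full fillings by ellipsoids exist for much more general targets \cite{BH,Ed}. For polydisks, Schlenk \cite{Sch} proved that $p(a)/\sqrt{2a}\to1$ as $a\to\infty$. As far as we know, it has remained open whether a thin polydisk can fully fill a ball. We show that it cannot.

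The exact value of $p(a)$ is known for small $a$. Hind and Lisi \cite{HL} proved that $p(2)=3$. Hutchings \cite{Hu3} proved that $p(a)=a+1$ on $[1,2]$ and $p(a)=2+a/2$ on $[2,12/5]$. Christianson and Nelson \cite{CN} extended the second formula to $a\le(5+\sqrt7)/3$. The other lower bounds in \cite{Hu3} meet the volume curve at $a=8$. Further obstructions built on the convex generators of \cite{Hu3} appear in the recent papers \cite{Co,MST}. The perimeter obstruction to full fillings in \cite{CGMM} reads $2a+2\ge3\sqrt{2a}$ here, and this holds for all $a\ge2$. We know of no earlier lower bound that exceeds the volume bound for large $a$. In the other direction, multiple folding \cite[Prop.~4.3.9]{Sch} gives
\begin{equation}\label{eq:fold}
p(a)\le\min_{j\ge1}\Big(\frac{a-2}{2j}+j+2\Big)\qquad\text{for } a>2,
\end{equation}
and the right side equals $\sqrt{2a}+2+o(1)$.

Our embeddings come from {\bf almost toric fibrations} (ATFs). Casals and Vianna \cite{CV} and Cristofaro-Gardiner, Holm, Mandini and Pires \cite{CGHMP} embedded ellipsoids by mutating a base diagram until a large triangle appears in it. Magill \cite{Ma} computed the effect of arbitrarily long words of mutations on the diagram of a Hirzebruch surface. She matched the outcome with a recursive family of obstructive classes, and obtained full fillings in the limit. We also find our embeddings in a base diagram, with a different visible shape. A polydisk can be seen over any strip of constant vertical thickness, even a bent one. Repeating the three mutations of $\CP^2$ in cyclic order produces a long strip of this kind, which spirals around the center of the diagram.

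Set
\[ N_d:=\frac{d(d+3)}2,\qquad s(a):=\min_{d\ge1}\frac{a-1+N_d}{d}. \]
The minimum is attained at $d$ when $1+\frac{d(d-1)}2\le a\le1+\frac{d(d+1)}2$, and on this interval $s$ increases from $d+1$ to $d+2$. The first four pieces of $s$ are
\[ a+1\ \text{ on }[1,2],\qquad 2+\tfrac a2\ \text{ on }[2,4],\qquad \tfrac{a+8}3\ \text{ on }[4,7],\qquad \tfrac{a+13}4\ \text{ on }[7,11]. \]
Our main result is the following. Its proof is in Section~\ref{sec:main}.

\begin{thm}\label{thm:main}
For all $a\ge1$,
\[ s(a)-1\ \le\ p(a)\ \le\ s(a). \]
Moreover, $p(a)>\sqrt{2a}$ for all $a\ge 1$, so no polydisk fully fills a four-ball or $\CP^2$, and
\[ \tfrac12\le\liminf_{a\to\infty}\big(p(a)-\sqrt{2a}\big)\le\limsup_{a\to\infty}\big(p(a)-\sqrt{2a}\big)\le\tfrac32 . \]
\end{thm}

The term $d=2j$ in $s(a)$ is smaller than the $j$th term of \eqref{eq:fold} by $\frac{j-1}{2j}$. Also $s(a)<2+a/2$ when $a>4$. So the upper bound is strictly better than \eqref{eq:fold} for every $a>4$. The lower bound improves on those of \cite{Hu3} once $a>7$. See Figure~\ref{fig:graph}.

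\begin{figure}[ht]
\centering
\begin{tikzpicture}
\begin{axis}[axis lines=left,xlabel=$a$,xmin=1,xmax=22,ymin=1,ymax=8.3,
 xtick={2,4,7,11,16,22},width=3.8in,height=2.2in]
\addplot[blue,thick] coordinates {(1,2) (2,3) (4,4) (7,5) (11,6) (16,7) (22,8)};
\addplot[red,thick] coordinates {(1,1) (2,2) (4,3) (7,4) (11,5) (16,6) (22,7)};
\addplot[black,dashed,domain=1:22,samples=60] {sqrt(2*x)};
\end{axis}
\end{tikzpicture}
\caption{The graph of $p$ lies between $s$ (blue) and $s-1$ (red). The dashed curve is the volume bound.}
\label{fig:graph}
\end{figure}

Mutations give only the upper bound. The lower bound is a special case of an obstruction for all ellipsoid targets. Let $0=e_0\le e_1\le e_2\le\cdots$ be the numbers $i\alpha+j\beta$ with $i,j\in\Z_{\ge0}$, listed with repetitions. These are the ECH capacities of $E(\alpha,\beta)$.

\begin{thm}\label{thm:obs}
If $a\geq 1$ and $P(a,1)\se E(\alpha,\beta)$, then there is an integer $k\ge1$ such that
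\[ e_k\ge a+k-1. \]
\end{thm}

The theorem does not say which $k$ works. Its proof uses all the indices together, since an induction on $k$ can be continued for as long as the inequality fails. Section~\ref{sec:obs} deduces that no polydisk fully fills any four-dimensional ellipsoid.

Several ingredients are taken from earlier work. The shear in Lemma~\ref{lem:strip} is of the kind used by Traynor \cite{T} and by Latschev, McDuff and Schlenk \cite{LMS}. The cylinder obtained by sliding all nodes away from the boundary is a basic tool of Schmitz \cite{Sz}. Linking with a Reeb orbit was used to control the ECH differential by Hutchings \cite{Hu4}, and intersections with the coordinate axes of toric domains are central to \cite{HRWY}. Following a Floer homology class through several action levels goes back, in embedding problems, to arguments such as those of \cite{GU}. The new steps are the spiral and the induction along the $U$-map.

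Theorem~\ref{thm:main} leaves a gap of $1$, so it does not determine $p$. The upper bound agrees with the exact values in \cite{HL,Hu3,CN}, and we expect it to be the answer.

\begin{conjecture}\label{conj}
For all $a\ge1$, we have $p(a)=s(a)$.
\end{conjecture}

\begin{remark}[Future Work]
(i) Section~\ref{sec:obs} explains that Conjecture~\ref{conj} amounts to controlling the index $k$ in Theorem~\ref{thm:obs}.

\noindent (ii) Our obstruction concerns a single polydisk. It does not decide whether many equal cubes can fully fill a ball.

\noindent (iii) The spiral should exist in the base diagrams of other rational surfaces, including the Hirzebruch surfaces of \cite{Ma}. The obstruction will need to change there, since $P(a,1)$ fully fills a product of spheres of areas $a$ and $1$.
\end{remark}

\section{Background and Definitions}\label{sec:back}

An almost toric fibration of a symplectic four-manifold is a Lagrangian torus fibration whose singularities are elliptic or focus-focus. The images of the focus-focus points are called {\bf nodes}. The regular values form an integral affine surface. Over a contractible open set $R$ of regular values, the manifold is symplectomorphic to $R\times(\R/\Z)^2$, with the standard form in action-angle coordinates. We refer to \cite{S,E} for these facts, and for nodal trades and nodal slides.

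\begin{definition}\label{def:diagram}
Let $\Delta_c$ be the triangle with vertices $O=(0,0)$, $X=(c,0)$ and $Y=(0,c)$. The {\bf height} on $\Delta_c$ is
\[ F(x,y):=\min\{y,\ c-x-y,\ x\}. \]
The {\bf sectors} $S_1,S_2,S_3$ are the sets where $F$ equals $y$, $c-x-y$ and $x$, respectively. They are separated by the three {\bf nodal rays}, which join the vertices to the point $(c/3,c/3)$. Given $h_O,h_X,h_Y\in(0,c/3)$, place a node at height $h_W$ on the ray from each vertex $W$. The segment from $W$ to this node is called a {\bf cut}. The {\bf monodromies} are
\begin{align*}
M_X(x,y)&=(x,y)+(x+2y-c)\,(-2,1),\\
M_Y(x,y)&=(x,y)-(2x+y-c)\,(1,-2),\\
M_O(x,y)&=(x,y)+(x-y)\,(1,1).
\end{align*}
\end{definition}

For any choice of the three heights, this is a base diagram of an ATF on $\CP^2_c$. It is obtained from the moment triangle by three nodal trades and three nodal slides \cite[Sec.~6]{S}. See Figure~\ref{fig:spiral}.

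The shear $M_W$ fixes the ray at $W$. With the boundary oriented counterclockwise, it takes the direction of the edge arriving at $W$ to that of the edge leaving $W$. The {\bf mutation} at $W$ applies $M_W^{-1}$ to the part of the diagram beyond the ray, and so straightens this corner. In particular, the affine structure of the base is standard away from the cuts, and it is continued across a cut by the following rule.
\begin{equation}\label{eq:rule}
\begin{minipage}{0.85\textwidth}
Let $\varphi$ be an integral affine map of $\R^2$. A map that equals $\varphi$ until it crosses the cut at $W$ counterclockwise, and equals $M_W\circ\varphi$ afterwards, is an integral affine map into the base.
\end{minipage}
\end{equation}

\begin{definition}
For a smooth function $g$ on an open interval $I$ of length $\ell$, put
\[ R_g:=\{(u,h)\ |\ u\in I,\ g(u)<h<g(u)+1\}. \]
A {\bf strip of length $\ell$} in the base of an ATF is an injective, locally integral affine map from some $R_g$ to the set of regular values.
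\end{definition}

\begin{lemma}\label{lem:strip}
If the base of an ATF on $\CP^2_c$ has a strip of length $\ell$, then the interior of $P(\ell,1)$ embeds symplectically in $\CP^2_c$.
\end{lemma}

\begin{proof}
Since $R_g$ is contractible, its preimage is $R_g\times(\R/\Z)^2$ with the form $du\wedge d\theta_1+dh\wedge d\theta_2$. Map $I\times(0,1)^3$ into this preimage by
\[ (u,\theta_1,v,\theta_2)\longmapsto\big(u,\ \theta_1-g'(u)\theta_2,\ h=v+g(u),\ \theta_2\big). \]
The two terms $\pm g'(u)\,du\wedge d\theta_2$ in the pulled back form cancel, so the map is symplectic. The image of a point determines $u$, $v$ and $\theta_2$, and then $\theta_1$, so the map is injective. Finally, an open rectangle is symplectomorphic to the open disk of the same area.
\end{proof}

The next lemma lets us construct embeddings in $\CP^2$ and obstruct them in the ball. Its proof is a standard neck stretching argument.

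\begin{lemma}\label{lem:line}
If $P(a,1)\se\CP^2_c$, then $P(\lambda a,\lambda)\se B(c)$ for every $0<\lambda<1$. Hence $p(a)=\inf\{c\ |\ P(a,1)\se\CP^2_c\}$.
\end{lemma}

\begin{proof}
Choose a compact strictly convex domain $K\subset P(a,1)$ that contains $P(\lambda a,\lambda)$ in its interior and has smooth nondegenerate boundary. Identify $K$ with its image in $\CP^2_c$. Every Reeb orbit on $\partial K$ has Conley--Zehnder index at least $3$ in a trivialization that extends over $K$ \cite{HWZ2}.

Fix a generic almost complex structure on the completion of $\CP^2_c\smallsetminus K$, and two generic points outside $K$. Stretch the neck inside a collar of $\partial K$ disjoint from $P(\lambda a,\lambda)$. At each stage there is an embedded holomorphic sphere of degree one through the two points \cite{G}. By \cite{BEHWZ}, a subsequence converges to a holomorphic building.

Cap off the ends of each nonconstant top level component inside $K$ to define its degree $d$. Its area equals $dc$ minus the total action of its ends, so $d\ge1$. The degrees add up to $1$. There is therefore just one such component, it is somewhere injective, and it passes through both points. If it has $r$ negative ends, its index is at most
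\[ (r-2)+6-3r=4-2r. \]
By genericity \cite{D}, the index is at least $4$. So $r=0$, and the building has no lower levels.

Thus, for a long enough neck, the holomorphic sphere misses $P(\lambda a,\lambda)$. A symplectomorphism of $\CP^2_c$ takes this sphere to a standard line \cite{G,Mc}, and the complement of a standard line is $B(c)$. The last assertion follows by scaling, together with the inclusion $B(c)\subset\CP^2_c$.
\end{proof}

\section{The Result of Mutations}\label{sec:mut}

In this section we compute the effect of mutating at $X,Y,O,X,Y,O,\dots$ in turn, and we use the result to find long strips. Define integral affine maps $\varphi_i$, for $i\in\Z$, by $\varphi_1=\mathrm{id}$ and
\[ \varphi_{3j+2}=M_X\circ\varphi_{3j+1},\qquad \varphi_{3j+3}=M_Y\circ\varphi_{3j+2},\qquad \varphi_{3j+4}=M_O\circ\varphi_{3j+3}. \]
Write $(u,h)$ for the coordinates on their domain, and set
\begin{gather*}
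\lambda_i(h):=ic-(3i-1)h,\qquad T(u,h):=(u+3c-9h,\ h),\\
D_i:=\{(u,h)\ |\ 0<h<c/3,\ \lambda_{i-1}(h)\le u\le\lambda_i(h)\}.
\end{gather*}
The sets $D_i$ tile $\R\times(0,c/3)$, and $T(D_i)=D_{i+3}$.

\begin{lemma}\label{lem:develop}
\begin{itemize}
\item[(i)] We have $\varphi_{i+3}=\varphi_i\circ T^{-1}$ for all $i$, and
\[ \varphi_2(u,h)=(2c-u-4h,\ u+3h-c),\qquad \varphi_3(u,h)=(h,\ 3c-u-7h). \]
\item[(ii)] The maps $\varphi_i|_{D_i}$ fit together to form a covering map
\[ \Phi:\R\times(0,c/3)\to\{0<F<c/3\}, \]
with deck group generated by $T$, and $F(\Phi(u,h))=h$.
\item[(iii)] The map $\Phi$ is locally integral affine in the interior of each $D_i$. It is also locally integral affine at a point $(\lambda_i(h),h)$ if the node on the corresponding ray is higher than $h$.
\end{itemize}
\end{lemma}

\begin{proof}
Composing the maps in Definition~\ref{def:diagram} gives the formulas for $\varphi_2$ and $\varphi_3$, and also
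\[ \varphi_4(u,h)=\varphi_3(u,h)+(u+8h-3c)(1,1)=(u-3c+9h,\ h). \]
So $\varphi_4=T^{-1}$, which proves (i).

Fix $h\in(0,c/3)$. The level set $\{F=h\}$ is the boundary of the triangle with vertices $(h,h)$, $(c-2h,h)$ and $(h,c-2h)$. By (i), the maps $\varphi_1,\varphi_2,\varphi_3$ take the three consecutive intervals $[\lambda_{i-1}(h),\lambda_i(h)]\times\{h\}$ onto its three sides, in counterclockwise order. This gives (ii). Part (iii) is the rule \eqref{eq:rule}.
\end{proof}

Thus the part of the base below all three nodes is a cylinder, with circumference $3c-9h$ at height $h$. A horizontal strip whose top is at height $h$ can run for length $3c-9h$ before it meets itself. The function $g$ in Lemma~\ref{lem:strip} may be as steep as we like. So the strip can then drop to the next layer, using almost no area to do so, and go around again. Put
\[ f_d(c):=dc-N_d+1. \]
In particular, $f_1(c)=c-1$, $f_2(c)=2c-4$ and $f_3(c)=3c-8$.

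\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[thick] (0,0)--(3,0)--(0,3)--cycle;
\draw[dashed] (0,0)--(0.7,0.7);
\draw[dashed] (3,0)--(1.6,0.7);
\draw[dashed] (0,3)--(0.7,1.6);
\node at (0.7,0.7) {$\times$};
\node at (1.6,0.7) {$\times$};
\node at (0.7,1.6) {$\times$};
\node[below left] at (0,0) {$O$};
\node[below] at (3,0) {$X$};
\node[left] at (0,3) {$Y$};
\node at (1.15,0.3) {\small $S_1$};
\node at (1.35,1.3) {\small $S_2$};
\node at (0.3,1.15) {\small $S_3$};
\begin{scope}[xshift=4.4cm]
\draw[->] (0,0)--(8.3,0) node[right] {$u$};
\draw[->] (0,0)--(0,3) node[above] {$h$};
\filldraw[fill=blue!15,draw=blue]
 (0.3,1.8)--(1.5,1.8)--(1.6,0.95)--(4.1,0.95)--(4.2,0.1)--(8,0.1)--
 (8,0.85)--(4.2,0.85)--(4.1,1.7)--(1.6,1.7)--(1.5,2.55)--(0.3,2.55)--cycle;
\node at (0.9,2.17) {\small $\ell_0$};
\node at (2.85,1.32) {\small $\ell_2$};
\node at (6.1,0.47) {\small $\ell_1$};
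\end{scope}
\end{tikzpicture}
\caption{Left: the base diagram of $\CP^2_c$. Right: the region $R_g$ of Proposition~\ref{prop:spiral} for $n=2$, not to scale. Each of the two lower steps wraps almost once around the center of the diagram.}
\label{fig:spiral}
\end{figure}

\begin{prop}\label{prop:spiral}
Let $d\ge1$, $c>d+1$ and $\ell<f_d(c)$. For suitable heights of the nodes, the base diagram of $\CP^2_c$ has a strip of length greater than $\ell$.
\end{prop}

\begin{proof}
Write $d=3n+k$ with $n\ge0$ and $k\in\{1,2,3\}$. For small $\sigma>0$, set
\[ t_j:=j(1+\sigma),\qquad t:=t_n+2\sigma,\qquad c':=c-3t. \]
Since $c-3n>k+1$, we may assume that $c'>k+1$. Put all three nodes at height $t_n+\sigma$. If $k\ge2$, raise the node at $X$ to a height in $(t+1,c/3)$. This interval is nonempty because $c'>3$. If $k=3$, raise the node at $Y$ to such a height as well.

Consider the open sets
\[ U:=\R\times(0,t_n+\sigma),\qquad V:=\big(t,\ t+f_k(c')\big)\times(0,t+1). \]
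Define $\Psi$ to be $\Phi$ on $U$. On $V$, let $\Psi$ equal $\varphi_1$ at the left end, and let it change from $\varphi_i$ to $\varphi_{i+1}$ across the line $u=\lambda_i(h)$ for $1\le i\le k-1$ only. We postpone the verification of the following statement to Lemma~\ref{lem:details}.
\begin{equation}\label{eq:Psi}
\begin{minipage}{0.85\textwidth}
The map $\Psi$ is a well defined, locally integral affine map from $U\cup V$ to the regular values. Two distinct points with the same image both lie in $U$ and differ by a power of $T$.
\end{minipage}
\end{equation}

For small $\eta>0$, the numbers
\[ \ell_0:=f_k(c')-2\eta,\qquad \ell_j:=3c-9t_j-2\eta\quad(1\le j\le n) \]
are positive. Define a smooth nonincreasing function $g$ on an interval $I$ with left endpoint $t$ as follows. First, $g$ equals $t$ on an interval of length $\ell_0$. Then, for $j=n,n-1,\dots,1$ in turn, $g$ descends to $t_j-1$ over an interval of length $\eta$, and stays at this value on an interval of length $\ell_j$. See Figure~\ref{fig:spiral}.

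We have $g\ge\sigma$. The part of $R_g$ over the first step and the first descent lies in $V$. The rest lies below height $t_n$, and hence in $U$. So $\Psi$ is defined on $R_g$.

To see that $\Psi$ is injective on $R_g$, fix $h<t_n+\sigma$. The slice of $R_g$ at height $h$ is an interval, because $g$ is monotone. It misses the first step, since $h<t$. It meets the step of length $\ell_j$ only when $t_j-1<h<t_j$, and these ranges of $h$ are disjoint. If it meets this step, its length is at most
\[ \ell_j+2\eta=3c-9t_j<3c-9h. \]
If it meets no step, its length is at most $\eta$, which is also less than $3c-9h$ for small $\eta$. So no two points of the slice differ by a power of $T$. By \eqref{eq:Psi}, the restriction of $\Psi$ to $R_g$ is a strip.

As $\sigma$ and $\eta$ tend to $0$, the length of $I$ tends to
\[ f_k(c-3n)+\sum_{j=1}^n(3c-9j)=dc-\Big(N_k+3nk+\frac{9n(n+1)}2\Big)+1. \]
The expression in parentheses equals $N_{3n+k}$, so the limit is $f_d(c)$.
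\end{proof}

\begin{example}
Take $d=3$ and $c=5$. Here $n=0$, and the strip is a rectangle that passes through the mutations at $X$ and $Y$. Its length can be arbitrarily close to $f_3(5)=7$. Hence $p(7)\le5$, whereas \eqref{eq:fold} gives $p(7)\le21/4$.
\end{example}

\section{Properties of the Reeb orbits of a polydisk}\label{sec:reeb}

This section proves the property of polydisks on which Theorem~\ref{thm:obs} rests. We first list what we need from embedded contact homology with $\Z/2$ coefficients. A general reference is \cite{Hu2}.

Let $Z\subset\C^2$ be a compact star-shaped domain whose boundary is smooth and has a nondegenerate Reeb flow. The ECH chain complex of $\partial Z$ is generated by {\bf orbit sets}. These are finite sets of embedded Reeb orbits with positive multiplicities, in which hyperbolic orbits have multiplicity one. We write them as products, and we denote the total action of $\Theta$ by $\A(\Theta)$. The differential $\partial$ and the chain map $U$ are defined using a generic almost complex structure $J$ on the symplectization. The generators of action less than $L$ span a subcomplex, whose homology is $\ECH^L(\partial Z)$.
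\begin{itemize}
\item[(E1)] If $\Theta'$ appears in $\partial\Theta$ or in $U\Theta$, then there is a $J$-holomorphic current from $\Theta$ to $\Theta'$, and $\A(\Theta)>\A(\Theta')$.
\item[(E2)] The differential changes the parity of the number of positive hyperbolic orbits.
\item[(E3)] Let $\beta/\alpha$ be irrational. On $\partial E(\alpha,\beta)$ the differential vanishes. The generators are $\zeta_0=\emptyset,\zeta_1,\zeta_2,\dots$, with $\A(\zeta_k)=e_k$ and $U\zeta_{k+1}=\zeta_k$.
\item[(E4)] A symplectic embedding of $Z$ into the interior of another such domain $Z'$ induces maps $\ECH^L(\partial Z')\to\ECH^L(\partial Z)$ for all $L>0$. They send $[\emptyset]$ to $[\emptyset]$, commute with $U$, and commute with the maps induced by inclusion when $L$ increases.
\end{itemize}
The first three statements can be found in \cite{Hu2}. For (E4), see \cite[Thm.~1.9]{HT}, \cite[Thm.~2.3]{Hu1} and \cite[Sec.~1]{Hu2}.

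In the next lemma, $\gamma$ is the boundary of the small disk factor. We count $\gamma^0=\emptyset$ as a power of $\gamma$.

\begin{lemma}\label{lem:link}
Let $a\ge1$, $0<\eps<\frac12$ and $L>0$. There is a domain $Z\subset P(a,1)$ as above, with an embedded elliptic Reeb orbit $\gamma$ of action at least $1-\eps$, such that the following holds. Suppose that $\A(\Theta)<L$ and that there is a $J$-holomorphic current from $\Theta$ to $\gamma^m$, where $m\ge0$. Then either $\Theta$ is a power of $\gamma$, or
\[ \A(\Theta)\ge(1-\eps)(a+m). \]
\end{lemma}

\begin{proof}
\emph{Step 1: the domain.} Fix a small irrational number $0<\theta<1/(2L)$. Choose a convex region $\Omega\subset[0,a)\times[0,1)$ that contains the point $(1-\frac\eps2)(a,1)$ and is bounded by the two axes and a smooth curve of nonvanishing curvature. We require the outer normal of the curve to be $(\theta,1)$ on the vertical axis and $(1,\theta)$ on the horizontal axis. Let $Z_0$ be the preimage of $\Omega$ under $(\pi|z_1|^2,\pi|z_2|^2)$.

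Over a point $w$ of the curve with outer normal $\nu$, the Reeb flow rotates $z_1$ and $z_2$ at the rates $\nu_1/\langle\nu,w\rangle$ and $\nu_2/\langle\nu,w\rangle$, measured in full turns. So the embedded Reeb orbits are as follows.
\begin{itemize}
\item The circle $\gamma=\{z_1=0\}$, to which we assign the type $(0,1)$.
\item The circle $\delta=\{z_2=0\}$, to which we assign the type $(1,0)$.
\item Orbits that foliate the tori where $\nu$ has rational slope. The type $(m_1,m_2)$ of such an orbit consists of the winding numbers of $z_1$ and $z_2$. Both are at least $1$.
\end{itemize}
An orbit of type $(m_1,m_2)$ has action $\max_{w\in\Omega}(m_1w_1+m_2w_2)$, which is at least $(1-\frac\eps2)(m_1a+m_2)$. The orbits $\gamma$ and $\delta$ are elliptic, and all their covers are nondegenerate. In the trivialization given by $z_2$, the rotation number of $\delta$ is $\theta$.

Let $Z$ be a generic $C^\infty$-small radial perturbation of $Z_0$ that is trivial to second order along $\gamma\cup\delta$. Then $\partial Z$ is nondegenerate, and $\gamma$ and $\delta$ keep their actions and rotation numbers. Every other embedded orbit of action less than $L$ is close to a cover of an orbit on one of finitely many of the tori. We again define its type by the winding numbers of $z_1$ and $z_2$, which are both positive. For a small enough perturbation, $Z\subset P(a,1)$, and each embedded orbit of type $(m_1,m_2)$ and action less than $L$ has action at least $(1-\eps)(m_1a+m_2)$. Let $(M_1,M_2)$ be the sum of the types of the orbits in $\Theta$, with multiplicities. Then
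\begin{equation}\label{eq:action}
\A(\Theta)\ge(1-\eps)(M_1a+M_2).
\end{equation}

\emph{Step 2: intersections with $\R\times\delta$.} Let $C$ be a $J$-holomorphic current from $\Theta$ to $\gamma^m$. It has no negative end at $\delta$, so the holomorphic cylinder $\R\times\delta$ is not one of its components. Hence $C$ meets this cylinder in finitely many points, and all of them count positively \cite{Si}. The cylinder is the zero set of $z_2$. So the intersection number is the total winding of $z_2$ around the positive ends of $C$, minus its total winding around the negative ends.

The negative ends have total winding $m$. The positive ends at orbits other than $\delta$ have total winding $M_2$. Consider a positive end at the $r$-fold cover of $\delta$. Since $r(1-\eps)a<L$, we have $r<2L$, and so $r\theta<1$. The winding of such an end is at most half the Conley--Zehnder index, rounded down \cite{HWZ1}. In the trivialization given by $z_2$, this bound is
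\[ \big\lfloor\tfrac12\CZ(\delta^r)\big\rfloor=\lfloor r\theta\rfloor=0. \]
We conclude that $M_2-m\ge0$.

If $\Theta$ is not a power of $\gamma$, then also $M_1\ge1$. The lemma now follows from \eqref{eq:action}.
\end{proof}

\begin{remark}
This is the point at which polydisks and ellipsoids differ. On $\partial E(a,1)$, the long orbit has rotation number $a$ rather than a number close to $0$. An end at that orbit can then wind about $a$ times, and the inequality $M_2\ge m$ is lost.
\end{remark}

\section{Proof of Main Theorem}\label{sec:main}

We prove the obstruction first, and then combine it with Proposition~\ref{prop:spiral}.

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Suppose that $P(a,1)\se E(\alpha,\beta)$, and that $e_k<a+k-1$ for all $k\ge1$. Since $e_k=O(\sqrt k)$, there is a $K\geq 1$ with $e_K<K$. We will use only the indices $k\le K$. The inequalities are strict, so we may enlarge the ellipsoid slightly and assume that $\beta/\alpha$ is irrational. For the same reason, there are $\kappa>0$ and $0<\eps<\frac12$ such that the numbers $L_k:=e_k+\kappa$ satisfy
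\begin{equation}\label{eq:levels}
L_{k+1}\le(1-\eps)(a+k)\quad\text{for }0\le k<K,\qquad\text{and}\qquad L_K\le(1-\eps)K.
\end{equation}
Take $Z$ and $\gamma$ from Lemma~\ref{lem:link}, with $L=L_K$. Let $x_k\in\ECH^{L_k}(\partial Z)$ be the image of $[\zeta_k]$ under the map in (E4). By (E3) and (E4), $x_0=[\emptyset]$, and $Ux_{k+1}$ is the image of $x_k$ in $\ECH^{L_{k+1}}(\partial Z)$.

We claim that for each $0\le k\le K$, the class $x_k$ is represented by a cycle $y_k$ that contains $\gamma^m$ for some $m\ge k$. For $k=0$, take $y_0=\emptyset=\gamma^0$.

Assume the claim for some $k<K$, and let $y_{k+1}$ be any cycle representing $x_{k+1}$. There is a chain $w$, all of whose generators have action less than $L_{k+1}$, such that
\[ Uy_{k+1}=y_k+\partial w. \]
By \eqref{eq:levels}, we have $L_{k+1}\le(1-\eps)(a+m)$. So (E1) and Lemma~\ref{lem:link} give the following: if $\A(\Theta)<L_{k+1}$, and $\gamma^m$ appears in $\partial\Theta$ or in $U\Theta$, then $\Theta$ is a power of $\gamma$.

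By (E2), one power of the elliptic orbit $\gamma$ never appears in the differential of another. Hence $\gamma^m$ does not appear in $\partial w$. As it appears in $y_k$, it must appear in $Uy_{k+1}$. Therefore $y_{k+1}$ contains a power $\gamma^{m'}$ such that $\gamma^m$ appears in $U\gamma^{m'}$. By (E1), $m'>m$, and so $m'\ge k+1$. This proves the claim.

The cycle $y_K$ now contains a generator of action at least $(1-\eps)K\ge L_K$. This is impossible, since $y_K$ lies in the subcomplex of action less than $L_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, choose $d$ with
\[ 1+\tfrac{d(d-1)}2\le a\le1+\tfrac{d(d+1)}2, \]
and let $c>s(a)$. Then $c>d+1$ and $a<f_d(c)$. By Proposition~\ref{prop:spiral} and Lemma~\ref{lem:strip}, the interior of $P(a,1)$ embeds in $\CP^2_c$. After scaling, $P(a,1)\se\CP^2_{\lambda c}$ for every $\lambda>1$. Lemma~\ref{lem:line} gives $p(a)\le c$, and hence $p(a)\le s(a)$.

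For the lower bound, suppose that $P(a,1)\se B(c)$. For the ball,
\begin{equation}\label{eq:blocks}
e_k=dc\qquad\text{when }N_{d-1}<k\le N_d.
\end{equation}
So Theorem~\ref{thm:obs} provides a $d\ge1$ with $dc\ge a+N_{d-1}$. Since $N_{d-1}=N_d-d-1$, we obtain
\[ c\ge\frac{a-1+N_d}d-1\ge s(a)-1. \]

Next, write
\[ s(a)=\frac32+\min_{d\geq 1}\Big(\frac{a-1}d+\frac d2\Big). \]
The minimum is at least $\sqrt{2a-2}$. Taking $d=\lceil\sqrt{2a}\,\rceil$ shows that it is at most $\sqrt{2a}+O(a^{-1/2})$. This gives the statement about the limits.

It also gives $p(a)\ge\sqrt{2a-2}+\frac12$, which exceeds $\sqrt{2a}$ when $a>81/32$. For $2\le a\le81/32$, we have $p(a)\ge p(2)=3>\sqrt{2a}$ by \cite{HL}. For $1\le a\le2$, we have $p(a)=a+1>\sqrt{2a}$ by \cite{Hu3}. So no polydisk fully fills a ball. By Lemma~\ref{lem:line}, the same is true for $\CP^2$.
\end{proof}

\section{The details of Proposition~\ref{prop:spiral}}\label{sec:details}

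Here we supply the computation that was postponed in Section~\ref{sec:mut}. We keep the notation from the proof of Proposition~\ref{prop:spiral}.

\begin{lemma}\label{lem:details}
Statement \eqref{eq:Psi} holds.
\end{lemma}

\begin{proof}
We treat the heights $h<t$ and $h\ge t$ separately.

Let $(u,h)\in V$ with $h<t$. We have $\lambda_k(t)=t+kc'$ and $f_k(c')<kc'$, and $\lambda_k$ is decreasing. Therefore
\[ \lambda_0(h)=h<u<\lambda_k(h). \]
So this part of $V$ lies in the interior of $D_1\cup\dots\cup D_k$, and $\Psi=\Phi$ there. In particular, the two definitions of $\Psi$ agree on $U\cap V$. The only lines $u=\lambda_i(h)$ that meet this part of $V$ have $1\le i\le k-1$. They correspond to the raised nodes, which are higher than $t+1$. The set $U$ is below all the nodes. By Lemma~\ref{lem:develop}, on $\{h<t\}$ the map $\Psi$ is locally integral affine, avoids the nodes, and satisfies $F\circ\Psi=h$. It identifies two points only when they differ by a power of $T$. This cannot happen outside $U$, because $k\le3$.

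It remains to consider $V\cap\{h\ge t\}$. We show that $\Psi$ maps this set injectively into $\{F\ge t\}$, and that it meets the cuts only as prescribed by \eqref{eq:rule}. Translate both the source and the target by $(-t,-t)$. Then $\{F\ge t\}$ becomes $\Delta_{c'}$, and the formulas for $\varphi_i$ and $\lambda_i$ hold with $c'$ in place of $c$. The set under consideration becomes
\[ Q:=\big(0,f_k(c')\big)\times[0,1). \]
The only cuts that meet $\Delta_{c'}$ are those of the raised nodes. These nodes now have heights in $(1,c'/3)$.

\emph{The case $k=1$.} Here $Q=(0,c'-1)\times[0,1)$ is contained in $\Delta_{c'}$. The map $\Psi$ is the identity, and there are no cuts.

\emph{The case $k=2$.} Here $u<2c'-4$, and the only cut lies on the line $x+2y=c'$. Where $u+2h\le c'$, the map is the identity and its image lies in $\Delta_{c'}$. Where $u+2h\ge c'$, the image point $(x,y)=\varphi_2(u,h)$ satisfies
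\[ x=2c'-u-4h>0,\qquad y=u+3h-c'\ge h\ge0,\qquad c'-x-y=h\ge0, \]
so it also lies in $\Delta_{c'}$. In both regions, $x+2y=u+2h$. The two images therefore lie on opposite sides of the line $x+2y=c'$. They meet this line only at heights less than $1$, that is, along the cut and below the node. So $\Psi$ is injective on $Q$, and \eqref{eq:rule} applies.

\emph{The case $k=3$.} Here $u<3c'-8<\lambda_3(h)$. On the part of $Q$ where $u\ge h$, the map $\Psi$ is given by $\varphi_i$ on $\{\lambda_{i-1}(h)\le u\le\lambda_i(h)\}$, for $i=1,2,3$. As in Lemma~\ref{lem:develop}, it is injective there, and it crosses the cuts at $X$ and $Y$ below their nodes.

On the part where $u<h$, the map is the identity. Since $c'>3$, the image of this part lies in the interior of $S_3$, and it has $y<1$. The only other points sent to the interior of $S_3$ are mapped by $\varphi_3$. They have
\[ y=3c'-u-7h>8-7h>1. \]
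So $\Psi$ is injective on $Q$. Finally, the ray at $O$ carries no cut inside $\Delta_{c'}$, so $\Psi$ is integral affine across the diagonal $u=h$.
\end{proof}

\section{Relation to Obstructions}\label{sec:obs}

In \cite{Ma}, the numerical data of the mutated diagrams coincide with the data of the obstructive classes. There is a similar coincidence here. The number $N_d$ is the number of generic points through which a plane curve of degree $d$ can be made to pass. By \eqref{eq:blocks}, the limiting length of the $d$th spiral is
\[ f_d(c)=e_k-k+1\qquad\text{for }k=N_d, \]
where the $e_k$ are those of $B(c)$. So the spirals realize the inequality of Theorem~\ref{thm:obs} at the last index of each block in \eqref{eq:blocks}. Our proof of the lower bound must also allow the first index $k=N_{d-1}+1$. The two choices give values of $c$ that differ by exactly $1$, and this is the gap in Theorem~\ref{thm:main}. Conjecture~\ref{conj} is equivalent to the assertion that, for the ball, the index in Theorem~\ref{thm:obs} can always be taken to be some $N_d$.

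We end with two consequences for general ellipsoids. Let $A=e_k$ be as in Theorem~\ref{thm:obs}. Decreasing $k$ while keeping $e_k$ fixed preserves the inequality. So we may assume that $k$ is the number of pairs $(i,j)\in\Z_{\geq0}^2$ with $i\alpha+j\beta<A$. Counting these pairs for each $j$ gives
\begin{equation}\label{eq:rows}
A-a+1\ \ge\ k\ \ge\ \frac1\alpha\sum_{j\ge0}(A-j\beta)_+ ,
\end{equation}
where $x_+:=\max\{x,0\}$.

\begin{cor}
If $a\ge 1$ and $P(a,1)\se E(\alpha,\beta)$, then
\[ a\le1+\beta\sum_{j\ge1}\Big(1-\frac j\alpha\Big)_+ . \]
\end{cor}

\begin{proof}
By \eqref{eq:rows}, $a-1\le A-\frac1\alpha\sum_{j\ge0}(A-j\beta)_+$. As a function of $A\ge0$, the right side is piecewise linear and tends to $-\infty$. So it attains its maximum at a break point $A=n\beta$. Its value there is $\beta\sum_{j=1}^n(1-j/\alpha)$.
\end{proof}

The sum is the total length of the slices of the moment triangle at positive integer heights. For example, if $\alpha$ is an integer, then $P(a,1)$ occupies at most the fraction $1-\frac1\alpha+\frac2{\alpha\beta}$ of the volume of $E(\alpha,\beta)$.

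\begin{cor}
No polydisk fully fills a four-dimensional ellipsoid.
\end{cor}

\begin{proof}
After scaling, suppose that $P(a,1)$ fully fills $E(\alpha,\beta)$, where $a\ge1$ and $\alpha\le\beta$. Then $2a=\alpha\beta$. Apply Theorem~\ref{thm:obs} to $E(\lambda\alpha,\lambda\beta)$ and let $\lambda\to1$. Only finitely many indices $k$ can occur, so the conclusion of the theorem holds for $E(\alpha,\beta)$, and hence so does \eqref{eq:rows}.

The polydisk contains the cube $P(1,1)$. By \cite[Thm.~1.18]{GH}, an embedding of this cube into an ellipsoid exists only if the inclusion does, up to arbitrarily small scaling. Thus $1/\alpha+1/\beta\le1$. In particular, $\alpha\beta\ge\alpha+\beta$ and $\beta\ge2$.

The function $x\mapsto(A-x\beta)_+$ is convex, so the trapezoid rule gives
\[ \sum_{j\ge0}(A-j\beta)_+\ge\frac{A^2}{2\beta}+\frac A2 . \]
Substituting this in \eqref{eq:rows} and using $\alpha\beta=2a$, we find
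\[ \frac{(A-2a)^2}{4a}+\frac A{2\alpha}\le1 . \]
Hence $A\le2\alpha$, and there are three possibilities.
\begin{itemize}
\item If $A=2\alpha$, then $A=2a=\alpha\beta$, so $\beta=2$.
\item If $A=\alpha$, then $k=1$ and $\alpha\ge a=\alpha\beta/2$, so again $\beta=2$.
\item If $\alpha<A<2\alpha$, then $A=\beta$ and $k=2$, so $\beta\ge\alpha\beta/2+1$. This forces $\alpha<2$. It also gives $\beta\ge(\alpha+\beta)/2+1$, that is, $\beta\ge\alpha+2>2\alpha$. This is a contradiction.
\end{itemize}
So $\beta=2$, and then $1/\alpha+1/\beta\le1$ gives $\alpha=2$ and $a=2$. But $P(2,1)$ does not fully fill $B(2)$, because $p(2)=3$ \cite{HL}.
\end{proof}

\end{document}
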